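# Aspherical projective surfaces and weak hyperbolization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study abelian covers of blown-up ball quotients, branched along arrangements of totally geodesic curves. We show that the fundamental group of any finite aspherical two-complex is a peripheral subgroup of the relatively hyperbolic fundamental group of an aspherical smooth projective surface. In particular, there is an aspherical smooth projective surface whose fundamental group contains no $\mathbb Z^2$ and is not Gromov hyperbolic. Weak hyperbolization therefore fails for projective manifolds, in the lowest possible dimension.

## 1. Introduction

The fundamental group of a closed aspherical three-manifold is either Gromov hyperbolic or contains $\mathbb Z^2$. The weak hyperbolization conjecture [13] proposes the same alternative in higher dimensions. It holds for real analytic manifolds of nonpositive curvature [2]. Outside the class of manifolds much more is known to go wrong. Italiano, Martelli and Migliorini [12] found a non-hyperbolic group with a finite classifying space and no Baumslag–Solitar subgroups, and Martelli [15] found a CAT(0) example. Cut-and-paste methods, such as the reflection trick and relative hyperbolization, insert exotic subgroups into fundamental groups of closed aspherical manifolds [17, 3].

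These methods do not produce complex structures, and aspherical projective manifolds come from more rigid constructions. The closest to ours are Hirzebruch's covers branched along line arrangements [11, 22], and the branched covers of ball quotients of Mostow–Siu [18] and Stover–Toledo [23]. The latter are negatively curved. Llosa Isenrich and Py [14] found finitely presented non-hyperbolic subgroups of hyperbolic Kähler groups, but these subgroups have no finite classifying space. To our knowledge, it has remained open whether weak hyperbolization holds for aspherical compact Kähler manifolds.

In this paper we show that it fails for projective surfaces. We encode an arbitrary finite aspherical two-complex in an arrangement of lines in the complex ball, and place this arrangement in a compact ball quotient. A suitable branched cover is then smooth and aspherical, and its fundamental group is hyperbolic relative to that of the complex. The results are stated in section 5.

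Let us fix the conventions. The ball $\mathbb B\subset\mathbb{CP}^2$ carries the complex hyperbolic metric with curvature in $[-4,-1]$. A *line* is a nonempty intersection of $\mathbb B$ with a projective line. Our arrangements are locally finite and have only double and triple points. Given an open set $U$, blow up its triple points. We write $\mathcal X_\infty(U)$ for the complement of the strict transforms of the lines, and $\mathcal X_p(U)$ for the orbifold of order $p$ along these strict transforms. The exceptional curves are neither removed nor ramified. The homotopy type of an orbifold is that of its classifying space.

By stratified Morse theory [9], the space $\mathcal X_\infty(U)$ changes as follows when a strictly convex region $U$ grows.

- **(M1)** When $U$ reaches a new line, a circle is added. It represents a meridian.
- **(M2)** When $U$ passes a double point, a torus is glued along the two local meridians.
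- **(M3)** When $U$ passes a triple point, a two-cell is glued along the Hopf fibre.

In (M2) and (M3) the boundary of $U$ is assumed transverse to the lines. For (M3), project from the point to $\mathbb{CP}^1$. This identifies a half-neighbourhood, up to homotopy, with $\mathbb C$ minus three points, and the blown-up neighbourhood with $\mathbb{CP}^1$ minus the same points. The rules for $\mathcal X_p$ are the same, with circles replaced by $B(\mathbb Z/p)$ and tori by products of two such spaces.

We use the following facts on relatively hyperbolic groups.

- **(R1)** [19, 8] A peripheral subgroup which is itself relatively hyperbolic can be replaced by its own peripheral subgroups. In particular, hyperbolic ones can be omitted. Relative hyperbolicity passes to subgroups of finite index. Peripheral subgroups are undistorted, and every Baumslag–Solitar subgroup, including $\mathbb Z^2$, is conjugate into one of them.
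- **(R2)** [20] If the group is torsion-free, and $t$ is neither a proper power nor conjugate into a peripheral subgroup, then $\langle t\rangle$ can be added to the peripheral subgroups.
- **(R3)** [21, 10, 24] Let $N_j$ be normal subgroups of the peripheral subgroups $H_j$, avoiding a certain finite set of nontrivial elements, and let $N$ be their normal closure. Then the groups $H_j/N_j$ embed in the quotient by $N$, which is hyperbolic relative to them. Moreover, $N$ is a free product of conjugates of the $N_j$, one for each coset of each $H_jN$.

## 2. The arrangement associated with a two-complex

Let $K$ be a finite connected aspherical two-complex and put $P=\pi_1(K)$. Up to homotopy, we may assume that $K$ is simplicial and that every edge lies in a triangle. Divide each triangle into three squares. Call the old vertices and the centres of triangles *black*, and the midpoints of edges *white*. From now on $K$ denotes this square complex, with edges oriented from black to white.

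We first record $K$ in a graph $\Lambda$. For each square take a vertex of degree four, called a *junction*, with one half-edge for each side. For each edge $e$ of $K$, join the half-edges corresponding to $e$ by a tree whose vertices have degree at most three. We call these vertices *ordinary*. If there is only one such half-edge, it ends at an ordinary vertex of degree one.

### A configuration of tangent lines

We use the model
$$\mathbb B=\{(z,w)\in\mathbb C^2: s>0\},\qquad s=\operatorname{Im}w-|z|^2 .$$
For $c\in\mathbb C$, $r>0$ and $h\in\mathbb R$, let $L(c,r,h)$ be the line
$$w=h+2i\bar cz+i(r^2-|c|^2).$$
On this line $s=r^2-|z-c|^2$, so it lies over the disc of radius $r$ about $c$.

Consider the lines $L(c,1,h)$ with $c=2(m+in)$ and $h\in 8mn+16\mathbb Z$, where $m,n\in\mathbb Z$. The closures of two of them meet exactly when
$$c'=c+2u,\qquad u^4=1,\qquad h'=h-4\operatorname{Im}(\bar cu).$$
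They then meet at one *contact point* of $\partial\mathbb B$. The contact graph covers the square grid, and a circuit around a cell of the grid changes $h$ by $\pm16$.

A subdivision of $\Lambda$ is an induced subgraph of the contact graph. Indeed, draw $\Lambda$ in the grid on a large scale, with transverse crossings, respecting the cyclic order of the sides at each junction. Lift the vertices arbitrarily. Near the beginning of each edge, wind around a cell until a large height is reached, and near its end wind back to the required height. Widely different heights for different edges separate the lifts at the crossings. Finally, remove shortcuts within each lifted edge. We keep the name $\Lambda$ for this subdivision, in which each original edge has length at least ten.

The automorphisms of $\mathbb B$ preserving $s$ allow us to move any contact point to the origin, with the two lines becoming $w=-2iz$ on the *left* and $w=2iz$ on the *right*. We fix such coordinates for each edge of $\Lambda$, always putting vertices of degree other than two on the left.

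### Bundles and rungs

We replace each vertex $w=\varphi(z)$ of $\Lambda$ by a *bundle* of lines
$$w=\varphi(z)+i\eta\,\psi(z),$$
where $\psi$ is affine and $\eta>0$ is small. An ordinary bundle has one line for each end of its edge $e$. A junction has one line for each corner of its square. Thus every bundle line is labelled by a vertex of $K$, and inherits its colour.

At a contact point belonging to $e$, the lines labelled by the ends of $e$ are called *active*. We denote them by $A,a$ on the left and $B,b$ on the right, the capital letters being black.

At an ordinary vertex not adjacent to a junction, take $\psi=1-100i$ for the black line and $\psi=-1+100i$ for the white line. At a junction with centre $c$, for the corner between the directions $u$ and $iu$, take
$$\psi=\gamma+3(1-i)\bar u(z-c).$$
Here $\gamma=-2-95i,\,-2-105i$ for the black corners and $\gamma=-4+95i,\,-4+105i$ for the white ones. At every contact point we require
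$$\psi_b=-\psi_A,\qquad \psi_B=-\psi_a. \tag{1}$$
This determines $\psi$ at the neighbours of junctions, where it differs from the above constants by less than $12$ on the unit disc. We obtain the following properties.

1. Within a bundle, the functions $\operatorname{Im}\psi$ are pairwise different at every point of the closed unit disc.
2. At a contact point, $\operatorname{Re}\psi$ equals $1$ for active black lines, equals $-1$ for active white lines, and is at most $-5$ for inactive lines.
3. At a contact point, $\operatorname{Im}\psi$ is within $8$ of $-100$ for active black lines, and within $8$ of $100$ for active white lines.

At each contact point add the small line
$$x=L\big(10^4\eta,\,(10^4+2)\eta,\,0\big),$$
called a *rung*. Its disc contains $z_1=\eta\psi_A/2$ and $z_2=\eta\psi_a/2$, and lies in $\operatorname{Re}z>-2\eta$. On the rung $w=O(\eta^2)$.

By (1), we can change each $\psi$ by $O(\eta)$ so that $A$ and $b$ meet $x$ over $z_1$, while $a$ and $B$ meet $x$ over $z_2$. Indeed, a line has to pass through at most two prescribed points, except at vertices of degree three. There the three points are related by rotations about the centre of the disc, and a constant $\psi$ serves for all of them.

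Let $\mathcal A$ be the resulting arrangement. For small $\eta$ its intersections are easy to list. Lines of the same bundle, or of non-adjacent bundles, are disjoint. A left line and a right line meet at a point where
$$s=\tfrac12\eta\operatorname{Re}(\psi+\psi')+O(\eta^2).$$
An inactive line meets the projective line of the rung over $\eta\psi/2+O(\eta^2)$, which is outside the disc of the rung. Hence each edge of $\Lambda$ contributes exactly one double point $A\cap B$ and two triple points $A\cap b\cap x$ and $B\cap a\cap x$. No two lines meet on $\partial\mathbb B$.

**Proposition 1.** *For the arrangement $\mathcal A$, the space $\mathcal X_\infty(\mathbb B)$ is homotopy equivalent to the presentation complex with one meridian for each line and the relators*
$$[A,B],\qquad Abx,\qquad Bax \tag{2}$$
*for each edge of $\Lambda$. The space $\mathcal X_p(\mathbb B)$ is obtained by replacing its circles by $B(\mathbb Z/p)$ and its tori by the corresponding products.*

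*Proof.* Apply (M1)–(M3) to the regions $\{s>s_0\}$, with $s_0$ decreasing to $0$. Only the attaching words remain to be found.

Call the direction of increasing $\operatorname{Im}w$ *up*, and put the base point far up. The *curtain* of a line is the set of points vertically below it. The generator of a line is the meridian reached vertically from above over the centre of its disc.

Near a contact point, a plane $w=\mathrm{const}$ meets the curtain of a left line in a ray pointing left, and that of a right line in a ray pointing right. These directions are correct up to $O(\eta)$. By property 1, rays from one bundle lie on different horizontals of the $z$-plane. Consequently, the path in a bundle line from any of its multiple points to the centre of its disc meets no other curtain. The vertical meridians at the multiple points are therefore the generators themselves, and the double point gives $[A,B]$.

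Now take a plane parallel to the rung and slightly above it. Over the disc of the rung the curtains form two horizontal walls. By property 3, the wall through $z_1$ has $\operatorname{Im}z<0$. It consists of $A$ on the left and $b$ on the right. The wall through $z_2$ has $\operatorname{Im}z>0$, and consists of $a$ on the left and $B$ on the right.

The centre of the disc, and the segments joining it to $z_1$ and $z_2$, lie between the walls. Positive loops around $z_1$ and $z_2$, based in this strip, read $Ab$ and $Ba$. The Hopf fibre is such a loop multiplied by the meridian of the rung, which gives (2). ∎

## 3. The group of the arrangement

Denote by $W_\infty$ and $W_p$ the fundamental groups of the two spaces in Proposition 1. The purpose of the relators (2) is that they imply
$$A^{-1}a=B^{-1}b. \tag{3}$$
Thus an element is carried unchanged from each bundle to the next.

We shall need an abelian quotient. Take a free abelian group with basis vectors $e_\beta$, indexed by the bundles, and $f_v$, indexed by the vertices of $K$. For the line $\ell$ labelled $v$ in the bundle $\beta$ put
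$$\mu(\ell)=e_\beta+f_v.$$
For a rung put
$$\mu(x)=-\mu(A)-\mu(b)=-\mu(B)-\mu(a).$$
This defines a homomorphism on $W_\infty$. Its values on any two different lines are linearly independent modulo every prime.

**Proposition 2.** *For every sufficiently large prime $p$, the space $\mathcal X_p(\mathbb B)$ is aspherical, and $W_p$ is hyperbolic relative to a subgroup isomorphic to $P$. The reduction of $\mu$ modulo $p$ vanishes on this subgroup.*

*Proof.* We first simplify the presentation complex by homotopy equivalences. Cancel each generator $x$ against one of its two cells. Using the torus $[A,B]$, deform the other cell to the relation (3). In each ordinary bundle replace the generator $a$ by $A^{-1}a$. Cancelling along the trees of $\Lambda$ leaves one such generator $g_e$ for each edge $e$ of $K$.

At a junction with black lines $A,A'$ and white lines $a,a'$, the remaining cells are
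$$A^{-1}a=g_1,\quad A'^{-1}a=g_2,\quad A'^{-1}a'=g_3,\quad A^{-1}a'=g_4 .$$
Cancel $a$ and $a'$, and slide one cell over the other. This leaves
$$g_1g_2^{-1}g_3g_4^{-1}=1,\qquad A^{-1}A'=g_1g_2^{-1}. \tag{4}$$

The generators $g_e$ and the first relations in (4) form the complex $K$ with all its vertices identified. This complex is aspherical, and its group $P'$ is the free product of $P$ with a free group. The subgroup $P$ is represented by closed edge paths, so $\mu(P)=0$.

The black lines labelled $v$, together with their tori, form the classifying space of a right-angled Artin group $R_v$. Its defining graph has no cycles of length three or four. The generators of $R_v$ coming from junctions are pairwise non-adjacent, and so freely generate a free group.

The second relations in (4) define a complex of groups with trivial edge and face groups. It has a vertex with group $P'$, joined by an edge to a vertex with group $R_v$ for each black $v$. A square of $K$ with black corners $v,v'$ gives a quadrilateral with corners at $P',R_v,P',R_{v'}$. Make this quadrilateral a hyperbolic rhombus, with angles $\pi/2$ at $P'$ and $\pi/3$ at the other corners.

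In the local development, the link at $R_v$ is a forest, by the freeness just noted. The link at $P'$ is bipartite, because one of $v,v'$ is an old vertex and the other is the centre of a triangle. It has no double edges, because the pair $v,v'$ determines the square and $g_1g_2^{-1}\ne1$ in $P'$. All links therefore have girth at least $2\pi$.

By [5, III.$\mathcal C$.4.17], the vertex groups embed in $W_\infty$ and the development is CAT($-1$). The vertex spaces are aspherical and the development is contractible, so $\mathcal X_\infty(\mathbb B)$ is aspherical. In particular $W_\infty$ is torsion-free. The linear isoperimetric inequality of the development shows that $W_\infty$ is hyperbolic relative to $P'$ and the $R_v$, in the sense of [19]. By (R1), we may replace $P'$ by $P$.

There is a homomorphism $W_\infty\to\mathbb Z$ equal to $0$ on black lines, $1$ on white lines and $-1$ on rungs. It vanishes on $P$ and on the $R_v$. Hence the meridians of white lines and rungs are neither peripheral nor proper powers. The homomorphism $\mu$ shows that no two of them are conjugate, even up to inversion. By (R2), we can add the cyclic groups they generate to the peripheral subgroups.

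Now kill the $p$-th powers of the generators in these cyclic groups and in each $R_v$, and leave $P$ unchanged. For large $p$ the kernels avoid any given finite set of nontrivial elements, so (R3) applies. The quotient is $W_p$. The image of $R_v$ is a graph product of finite groups over a graph without four-cycles, and is hyperbolic [16]. Thus $W_p$ is hyperbolic relative to $P$.

Finally, let $N$ be the kernel of $W_\infty\to W_p$. By Proposition 1, the universal cover of $\mathcal X_p(\mathbb B)$ is obtained from a $K(N,1)$ by gluing contractible spaces along the lifts of the filled peripheral subspaces. By (R3), $N$ is the free product of the fundamental groups of these lifts. The result of the gluing is therefore contractible. ∎

We fix such a prime $p\ge5$. Call a subarrangement of $\mathcal A$ *elementary* if its lines are concurrent in $\mathbb{CP}^2$, or if it contains at most one bundle line.

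In the first case the lines are disjoint in $\mathbb B$ or form a single multiple point. In the second case the proof of Proposition 1 gives a graph product of copies of $\mathbb Z/p$, over a graph consisting of a star and isolated vertices. Hence for an elementary subarrangement, $\mathcal X_p(\mathbb B)$ is aspherical. Its group is virtually free or is the triangle group $(p,p,p)$, and in either case it is hyperbolic.

## 4. Arrangements in a compact ball quotient

The topology of $\mathcal A$ and of its subarrangements is stable under small perturbations of the ball and of the bundle lines, provided that each rung is kept through $A\cap b$ and $a\cap B$. We use this freedom to make $\mathcal A$ arithmetic.

Separating geodesic hypersurfaces by congruence conditions is a familiar device (see [4]). Here an additional precaution is needed. Translates of the lines can form incomplete copies of $\mathcal A$, and we have to ensure that all such copies are elementary.

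Let $E=\mathbb Q(e^{2\pi i/m})$, where the prime $m$ is large compared with the number of lines. Let $F$ be its maximal real subfield and $\mathcal O$ its ring of integers. All residue fields of $E$ and $F$ have at least $\sqrt m$ elements, and every coset of a nonzero ideal of $\mathcal O$ is dense in $\mathbb C$.

Represent each line $\ell_j$ by the vector $v_j$ of coefficients of its equation. Perturb the bundle lines so that $v_j=(s_j,t_j,1)\in\mathcal O^3$. Choose the $s_j$ distinct, and then choose the $t_j$ pairwise incongruent modulo every prime dividing some $s_j-s_k$. Any two bundle vectors are then independent modulo every prime. The rungs are defined over $E$, and we choose integral vectors for them too.

Call a prime of $F$ *bad* if it lies below a prime dividing a nonzero determinant $\det(v_i,v_j,v_k)$. By weak approximation there is a Hermitian form $H$ on $E^3$ with the following properties.

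- At the given embedding it is close to the form dual to the one defining $\mathbb B$.
- At the other real places of $F$ it is definite.
- At each bad prime it is integral, and $\det H$ and the Gram determinants of all pairs of bundle vectors are units.

For the last condition, note that each of these determinants is a polynomial of degree at most three in the entries of $H$, nonzero modulo the prime. The size of the residue field exceeds the sum of their degrees, so they can be made nonzero simultaneously. We now take for $\mathbb B$ the ball defined by $H$.

Fix $o\in\mathbb B$. Choose $R_0$ so that all lines of $\mathcal A$ meet $B(o,R_0)$, and so that points on different lines have Gromov product at most $R_0$ at $o$. This is possible because the boundary circles of the lines are disjoint.

**Proposition 3.** *For every sufficiently large $\sigma$ there are a torsion-free cocompact congruence lattice $\Gamma$ in the unitary group of $H$, disjoint $\Gamma$-invariant families of lines $\mathcal L_j\ni\ell_j$, and a $\Gamma$-invariant set of points, called centres, with the following properties.*

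1. *The lines within each $\mathcal L_j$ are more than $100\sigma$ apart.*
2. *For each centre $y$ there is an isometry $g$ with $go=y$ such that the lines meeting $B(y,10\sigma)$ are the lines $g\ell_j\in\mathcal L_j$, $j\in I_y$. The subarrangement indexed by $I_y$ is either all of $\mathcal A$ or elementary.*
3. *The centres are more than $5\sigma$ apart. Every multiple point is within $R_0$ of a centre. If $B(q,\sigma)$ meets two lines, then $q$ is within $3\sigma$ of a centre.*

*Proof.* For a large integer $N$, let $\Gamma$ be the group of $H$-unitary matrices over $\mathcal O$ congruent to $1$ modulo $N$. Let $\mathcal L_j$ consist of the lines given by the vectors $v\in\mathcal O^3$ with
$$H(v,v)=H(v_j,v_j),\qquad v\equiv v_j \pmod N .$$

Suppose that $v$ and $v'$ give lines of $\mathcal L_j$ and $\mathcal L_k$ at distance at most $100\sigma$. All conjugates of $H(v,v')$ are then bounded independently of $N$. At the given embedding this follows from the distance formula, and at the other places from the Cauchy–Schwarz inequality. For large $N$ the congruence forces
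$$H(v,v')=H(v_j,v_k).$$
Since $H$ is anisotropic over $E$, the case $j=k$ gives $v=v'$. This proves the first assertion. By Witt's theorem, the vectors of the lines meeting any ball of radius $20\sigma$ are $gv_j$, $j\in I$, for some index set $I$ and some unitary $g$ defined over $E$.

Suppose that $I$ is not elementary. It then contains bundle indices $i,j$ and an index $k$ with $\Delta=\det(v_i,v_j,v_k)\ne0$. We have $\Delta\det g\equiv\Delta \pmod N$, and all conjugates of $\det g$ have modulus one. For large $N$ this gives $\det g=1$.

Away from the bad primes, $v_i,v_j,v_k$ form a basis, so $g$ is integral there and congruent to $1$ modulo $N$. At a bad prime, use instead the vector $u(v_i,v_j)$ defined by
$$H(\,\cdot\,,u)=\det(\,\cdot\,,v_i,v_j).$$
By the choice of $H$, the vectors $v_i,v_j,u$ form a basis at this prime. Also $gu=u(gv_i,gv_j)\equiv u \pmod N$. Hence $g\in\Gamma$, and the whole of $g\mathcal A$ is present.

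It remains to choose the centres. Two lines at distance at most $2\sigma$ have the form $g'\ell_j,g'\ell_k$. Consider all lines meeting $B(g'o,20\sigma)$, write them as $g\ell_j$, $j\in I$, and put $y=go$. The original two lines pass within $R_0$ of both $y$ and $g'o$, so $d(y,g'o)$ is bounded in terms of $R_0$. Thus the lines considered are exactly those meeting $B(y,10\sigma)$. By the previous paragraph, they form either a full or an elementary copy.

If two such sets of lines have centres within $5\sigma$, each contains the other. The stabilizer of such a set in $\Gamma$ has a bounded orbit and is therefore trivial. So we can choose one $g$ for each set, equivariantly. The last assertions follow from the bound on Gromov products. ∎

We call the set of lines meeting $B(y,10\sigma)$ the *cluster* of $y$.

## 5. Construction of the surface

Fix $R$ much larger than $R_0$, and then $\sigma$ much larger than $R$. In this section $\mathcal X_p$ refers to the infinite arrangement $\mathcal L=\bigcup_j\mathcal L_j$. Put $B_y=B(y,2R)$. By section 3, each $\mathcal X_p(B_y)$ is aspherical, and its fundamental group $W_y$ is either $W_p$ or hyperbolic.

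We pass from these pieces to the whole ball by Morse theory for a distance function, as was done for orthogonal arrangements in [1].

**Proposition 4.** *The orbifold $\mathcal X_p(\mathbb B)$ is aspherical, and each $W_y$ embeds in its fundamental group.*

*Proof.* Let $f$ be the distance from a generic point $q$ lying more than $3R$ from all centres. Consider the exhaustion
$$\Omega_\rho=B(q,\rho)\cup\bigcup_{f(y)<\rho+R}B_y .$$

Let $S$ be either $\mathbb B$ or a line of the cluster of $y$. If the point of $S$ nearest to $q$ is outside $\overline{B_y}$, then moving towards it from a point of $S$ near $y$ shows that
$$\min_{S\cap\overline{B_y}}f<f(y)-\tfrac32R. \tag{5}$$
For generic $q$, this nearest point is never on $\partial B_y$.

Suppose that $B_y$ has already been added, and take a point of $S\cap\partial B_y\cap\partial B(q,\rho)$. By (5), it does not minimize $f$ on $S\cap\overline{B_y}$. By convexity, some direction tangent to $S$ decreases both $f$ and the distance to $y$. Thus the corners of $\Omega_\rho$ produce no critical values. Multiple points never lie on $\partial\Omega_\rho$. The homotopy type therefore changes only by (M1), or when a ball $B_y$ is added.

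In the latter case $\rho=f(y)-R$, and $B_y$ is glued along the convex set $B_y\cap B(q,\rho)$. Every point of this set has Gromov product at least $R$ with $q$ at $y$. Any two of its points consequently have Gromov product greater than $R_0$, so the set meets at most one line. Hence $\mathcal X_p(B_y)$ is glued along a point or along $B(\mathbb Z/p)$.

Linking numbers with the lines, composed with $\mu$, show that meridians have order $p$ on both sides. Each step is thus a union of aspherical spaces along a $\pi_1$-injective aspherical subspace. Both assertions follow by passing to the limit. ∎

The image $D_j$ of $\mathcal L_j$ in $\Gamma\backslash\mathbb B$ is a smooth totally geodesic curve, possibly disconnected. We use the following theorem of Stover and Toledo [23, Theorem 1.5 and Proposition 5.1]:

> If $D$ is a smooth totally geodesic divisor in a smooth compact congruence ball quotient of simple type, and $p\ge2$, then some finite unramified cover admits a cyclic $p$-fold cover branched along the preimage of $D$. It is defined by a $p$-th root of the line bundle of that preimage.

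Apply this to every $D_j$ and pass to a common cover $X$. We replace $\Gamma$ by $\pi_1(X)$ and keep the names $D_j$. There is then a homomorphism from $\pi_1(X\setminus\bigcup D_j)$ to a finite vector space over $\mathbb Z/p$ which sends the meridians of $D_j$ to $\mu(\ell_j)$ modulo $p$. It kills the Hopf fibres at triple points. It therefore defines a homomorphism $\chi$ on
$$G=\pi_1^{\mathrm{orb}}\big(\Gamma\backslash\mathcal X_p(\mathbb B)\big).$$

The isotropy groups of this orbifold are $\mathbb Z/p$ along the curves and $(\mathbb Z/p)^2$ at double points. Since the values of $\mu$ are pairwise independent, $\chi$ is injective on each of them. The finite cover $Y$ defined by $\ker\chi$ is thus a smooth complex surface. It is projective, being finite over a blow-up of $X$, and it is aspherical by Proposition 4.

The proof of the next statement is given in the Appendix.

**Proposition 5.** *For sufficiently large $R$ and $\sigma$, the group $G$ is hyperbolic relative to the groups $W_y$, one for each $\Gamma$-orbit of centres.*

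**Theorem 1.** *For every finite connected aspherical two-complex $K$ there is an aspherical smooth complex projective surface $Y$ such that $\pi_1(Y)$ is hyperbolic relative to a finite nonempty family of subgroups isomorphic to $\pi_1(K)$.*

*Proof.* At least one cluster is full, since $\mathcal A\subset\mathcal L$. By Propositions 2 and 5 and (R1), the group $G$ is hyperbolic relative to copies of $P$. They lie in the normal subgroup $\ker\chi=\pi_1(Y)$, which has finite index. So $\pi_1(Y)$ is hyperbolic relative to finitely many of their conjugates. ∎

**Theorem 2.** *There is an aspherical smooth complex projective surface whose fundamental group contains no $\mathbb Z^2$ and is not Gromov hyperbolic. This group does not even embed in a hyperbolic group.*

*Proof.* Let $K$ be the mapping torus of the doubling map of the circle. It is aspherical, and $P=\mathbb Z[1/2]\rtimes\mathbb Z$ is the Baumslag–Solitar group $BS(1,2)$. Its abelian subgroups are locally cyclic. By Theorem 1 and (R1), the group $\pi_1(Y)$ contains no $\mathbb Z^2$. It contains $\mathbb Z[1/2]$, whereas abelian subgroups of hyperbolic groups are virtually cyclic. ∎

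## 6. Summary and discussion

We have shown that aspherical projective surfaces admit a relative hyperbolization procedure for two-complexes, and that weak hyperbolization fails for them. The dimension is the least possible, since the alternative holds for curves.

The surfaces obtained are Kobayashi hyperbolic. Indeed, an entire curve in $Y$ projects to a point of $X$, and the positive-dimensional fibres of $Y\to X$ are unions of Fermat curves of degree $p$. So even the absence of both entire curves and $\mathbb Z^2$ subgroups does not force an aspherical projective surface to have hyperbolic fundamental group.

The group in Theorem 2 contains $BS(1,2)$. We therefore do not settle the stronger question of whether an aspherical projective manifold with no Baumslag–Solitar subgroups must have hyperbolic fundamental group. By Theorem 1 and (R1), any counterexample among finite aspherical two-complexes would give one among projective surfaces. The examples of [12, 15] have higher dimension and cannot be used in this way.

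## Appendix

We prove Proposition 5. We use the local-to-global theorem for hyperbolicity [7, Theorem A.1]. It states that for every $\delta$ there is a radius such that a simply connected geodesic space is hyperbolic whenever all its balls of that radius satisfy the four-point condition with constant $\delta$.

*The models.* Let $\mathcal A'$ be $\mathcal A$ or an elementary subarrangement, possibly empty or a single line. Take the universal cover of its orbifold $\mathcal X_p(\mathbb B)$, and let $C$ be the part over $\overline{B(o,R)}$. Pull back the hyperbolic length element, modified inside $B(o,R)$ so as to be Riemannian on the blow-up. Attach the cusp $C\times(-\infty,R]$ with length element
$$|dr|+e^{(r-R)/2}ds .$$
Call the result $M$. Outside the cusp, let $r$ be the distance from $o$ measured in $\mathbb B$. We claim that $M$ is hyperbolic.

As a point tends to infinity along a line, $\nabla r$ approaches, with its derivatives, the gradient of a Busemann function, and this gradient is tangent to the line. The other lines are then far away. For large $R$ we can therefore make a $C^1$-small change of $\nabla r$ on $\{r\ge R\}$ to obtain a vector field $\xi$, tangent to all lines, with $\xi r=1$. The Hessian of $r$ is at least $1$ on its level sets, so the flow of $\xi$ expands them at rate at least $1/2$.

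This flow lifts to $M$, and we continue it downwards through the cusp. We get maps from higher level sets of $r$ to lower ones, and a descent by $t$ multiplies lengths by at most $e^{-t/2}$. Up to bi-Lipschitz equivalence, the length of a path is the variation of $r$ plus its horizontal length. We use this form of the metric for the following estimate.

For $x,y\in M$, let $m(x,y)$ be the supremum of the levels, not above $r(x)$ or $r(y)$, at which the images of $x$ and $y$ are within horizontal distance $1$. Then
$$d(x,y)=r(x)+r(y)-2m(x,y)+O(1). \tag{6}$$
For the upper bound, descend, cross and ascend. For the lower bound, a path reaching the level $m$ has at least the required vertical length. A path whose lowest level is $m+t$, with $t>0$, saves at most $2t$ vertically, but has horizontal length at least $e^{t/2}$.

The contraction also gives
$$m(x,z)\ge\min\{m(x,y),m(y,z)\}-2\log2 .$$
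Together with (6) and the tetrahedron lemma [6, §2.1], this yields the four-point condition. So $M$ is hyperbolic. There are finitely many models, and hence one constant $\delta$ serves for all of them. It does not depend on $\sigma$.

*The global space.* Make the same modification of the metric and attach the same cusps, at every centre, to the universal cover of $\Gamma\backslash\mathcal X_p(\mathbb B)$. This gives a simply connected proper geodesic space $Z$ with a proper isometric action of $G$. The action is cocompact outside the cusps. Since $\Gamma$ acts freely on the centres, the cusp stabilizers are the conjugates of the $W_y$.

By Proposition 4, each component over $B(y,10\sigma)$ is isometric, as a length space, to the corresponding part of a model. A ball of radius $\sigma$ centred more than $3\sigma$ from all centres meets at most one line. A component over it is either the ball itself or its $p$-fold cyclic branched cover, and these occur in the models with no line or one line.

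Thus every ball of radius $\sigma/10$ in $Z$ is isometric to a subset of a model. For large $\sigma$, the local-to-global theorem shows that $Z$ is hyperbolic.

Finally, the Švarc–Milnor lemma and (6) identify each cusp, up to quasi-isometry, with the combinatorial horoball over a Cayley graph of $W_y$. So $Z$ is quasi-isometric to the cusped space of the pair $(G,\{W_y\})$. The hyperbolicity of that space is equivalent to relative hyperbolicity [10]. ∎
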